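# Approximating the hafnian of every non-negative matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\epsilon>0$, we construct a deterministic polynomial time algorithm that approximates the hafnian of an arbitrary $n\times n$ non-negative symmetric matrix within a factor of $(1+\epsilon)^n$. In particular, it counts the perfect matchings of any graph with this accuracy. Such accuracy was recently achieved for permanents, while for hafnians the best known factor was $c^n$ for an absolute constant $c>1$.

## 1. Introduction and main results

Let $V$ be a set of $n$ vertices, $n$ even, and let $A=(a_{uv})$ be a symmetric matrix indexed by $V$. The *hafnian* of $A$ is
$$\operatorname{haf}A=\sum_M\ \prod_{\{u,v\}\in M}a_{uv},$$
where $M$ ranges over the perfect matchings of $V$. The hafnian of an adjacency matrix counts the perfect matchings of the graph, and bipartite graphs correspond to permanents.

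The permanent is $\#P$-hard to compute [Va79], but for non-negative matrices it has a fully polynomial randomized approximation scheme [J+04]. In deterministic polynomial time, the approximation factor went from $\exp(n)$ [L+00] to $2^{n/2}$ [AR19], and recently to $(1+\epsilon)^n$ [DJ26] and $\exp(o(n))$ [K+26].

Less is known about hafnians. Barvinok [Ba16] approximated permanents and hafnians of matrices near the all-ones matrix in quasi-polynomial time; see [Ba17] and [Yi26] for wider classes of dense matrices. He pointed out two gaps for general non-negative hafnians: there was no randomized approximation scheme, and no deterministic approximation within $c^n$. The first gap was closed in [OA26a], see also [LM26]. The second is closed by the entropy inequality of [OA26b], conjectured in [A+18]. To our knowledge, no deterministic polynomial time algorithm was known in which the base $c$ can be taken arbitrarily close to 1. We give one.

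**(1.1) Theorem.** *For every fixed $\epsilon>0$ there is a deterministic polynomial time algorithm which, given an $n\times n$ symmetric matrix $A$ with non-negative rational entries, computes a number $\alpha$ such that*
$$\operatorname{haf}A\ \le\ \alpha\ \le\ \exp(\epsilon n)\operatorname{haf}A.$$

### (1.2) The idea of the algorithm

For $B\subset V$, let $E(B)$ be the set of pairs (edges) inside $B$ and let $\delta(B)$ be the set of pairs with exactly one end in $B$. Put $E=E(V)$. For $x\in\mathbb R^E$ and $W\subset E$, write $x(W)=\sum_{e\in W}x_e$ and $\|x\|=\sum_e|x_e|$. Let $\mathcal M(V)$ and $\mathcal P(V)$ be the convex hulls of all matchings and of all perfect matchings.

A random matching $M$ has entropy $H(M)$ and *marginals* $y_e=\mathbf P(e\in M)$. It is *dominated* by $x$ if $y\le x$. For $y\in\mathcal M(V)$, let $h(y)$ be the largest entropy of a random matching with marginals $y$. Then $h$ is concave and
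$$\ln\operatorname{haf}A=\max\Bigl(h(x)+\sum_e x_e\ln a_e\Bigr),\tag{1.2.1}$$
where the maximum is over the $x\in\mathcal P(V)$ supported on the positive entries of $A$. So we want to compute $h$ within an additive error of $\epsilon n$. Put
$$\phi(s)=s-s\ln s,\qquad F(y)=\sum_e\phi(y_e),\qquad D(M)=F(y)-H(M),\qquad \Delta(y)=F(y)-h(y).$$
We call $D(M)$ the *deficiency* of $M$. Thus $\Delta(y)$ is the least deficiency possible with marginals $y$.

If a small fraction of the vertices may stay exposed (unmatched), the entropy can be computed by local methods. The obstacle is parity. A perfect matching crosses $\delta(B)$ a number of times congruent to $|B|$ modulo 2. In a long narrow graph, two exposed vertices reverse this parity on linearly many cuts, and the marginals need not reveal it.

To keep track of parity, let $\psi_B(M)$ be the least integer that is at least $|M\cap\delta(B)|$ and has the parity of $|B|$. Equivalently,
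$$\psi_B(M)=|M\cap\delta(B)|+\omega_B(M),\tag{1.2.2}$$
where $\omega_B(M)\in\{0,1\}$ is the parity of the number of exposed vertices in $B$. Deleting edges never increases $\psi_B$. Hence any part $M$ of a random perfect matching with marginals $x$ satisfies
$$\mathbf E\,\psi_B(M)\le x(\delta(B)).\tag{1.2.3}$$

Our main structural result says that these inequalities, for one laminar family of cuts of small weight, are the only obstacle to an exponential reduction in the density of exposed vertices. A family is *laminar* if any two of its sets are nested or disjoint. Throughout, the constants in $O(\cdot)$ are absolute and $L$ exceeds a sufficiently large absolute constant.

**(1.3) Theorem.** *Let $x\in\mathcal P(V)$ and $t=\exp(-L)$. There is a laminar family $\mathcal L$ of at most $n$ sets, each with $x(\delta(B))\le L^2$, such that the following holds. If a random matching $M$ has marginals $y\le x$ and*
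$$\|x-y\|\le \frac n{L^2},\qquad \sum_{B\in\mathcal L}\Bigl(\mathbf E\,\psi_B(M)-x(\delta(B))\Bigr)_+\le\frac n{L^2},\tag{1.3.1}$$
*then $\Delta\bigl((1-t)x\bigr)\le D(M)+O(n/L)$.*

We prove Theorem 1.3 in Section 4. The algorithm, presented in Section 3, imposes (1.2.3) on distributions of matchings of bounded sets of vertices. In Section 5 we iterate Theorem 1.3 along a tower of scales, and in Section 6 we deduce that the algorithm is accurate.

### (1.4) Question

Can the factor in Theorem 1.1 be improved to $\exp(n^{1-\epsilon})$? Applied to block-diagonal matrices, this would give a deterministic fully polynomial approximation scheme, which is open even for permanents. Our method does not come close to that: the degree of our running time is doubly exponential in $\epsilon^{-1}\ln\epsilon^{-1}$.

### (1.5) Ramifications and related ideas

Section 7 treats matchings of a given size and subgraphs with given degrees.

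Several ingredients have predecessors. The recursion in Lemma 3.2 and its correlation decay are from [Go81] and [B+07]. Consistent local distributions are from [SA90]. Lemma 2.3 is a weak form of the theorem of [OA26b]. Pairs of exposed vertices under the measures of Section 4 were studied by Kahn and Kayll [KK97]. Adding auxiliary edges with hierarchical weights is an idea that we take from the randomized algorithm of [OA26a].

## 2. Entropy of random matchings

### (2.1) Polytopes and Gibbs matchings

By Edmonds' theorem [Ed65], a vector $y\ge0$ lies in $\mathcal M(V)$ if and only if $y(\delta(v))\le1$ for all $v$ and $y(E(B))\le(|B|-1)/2$ for all odd $B$. In particular, it suffices that $y(\delta(v))\le 2/3$ for all $v$. A vector $x\ge0$ lies in $\mathcal P(V)$ if and only if $x(\delta(v))=1$ for all $v$ and $x(\delta(B))\ge1$ for all odd $B$.

The function $h$ is concave and upper semicontinuous on a polytope, so it is continuous. The distribution attaining $h(y)$ is unique by strict concavity of entropy, so it depends continuously on $y$.

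For any non-negative function $g$ on matchings we have
$$H(M)+\mathbf E\ln g(M)\le\ln\sum_N g(N),\tag{2.1.1}$$
with equality when the law of $M$ is proportional to $g$. If $g(N)=\prod_{e\in N}\lambda_e$, we denote the sum by $Z(\lambda)$ and call such an $M$ the *Gibbs matching* with weights $\lambda$. For a Gibbs matching, let $q(S)$ be the probability that all vertices of $S$ are exposed. Its marginals are $\lambda_e\,q(e)$.

If $y\in(1-\eta)\mathcal M(V)$ for some $\eta>0$, then $y$ is interior to the matching polytope of its support, and by Lagrange multipliers $h(y)$ is attained by a Gibbs matching.

If $\lambda_e=p_e\exp(w_e)$ and $M$ has marginals $y$ supported on the support of $p$, then
$$H(M)+\sum_e y_e\ln\lambda_e=\|y\|-D(M)+\langle y,w\rangle-K(y,p),\quad\text{where}\quad K(y,p)=\sum_e y_e\ln\frac{y_e}{p_e}.\tag{2.1.2}$$

### (2.2) Properties of the deficiency

The function $\phi$ is concave and increasing on $[0,1]$. It bounds the binary entropy from above, and
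$$\phi(s)\le Ls+\exp(-L).\tag{2.2.1}$$
By subadditivity of entropy, $D(M)\ge0$, and for disjoint sets of edges $E_j$,
$$D(M)\ge\sum_j D(M\cap E_j).\tag{2.2.2}$$
Equality holds if the parts $M\cap E_j$ are independent and make up $M$.

The deficiency is the relative entropy of $M$ with respect to independent Poisson variables with means $y_e$. So it does not increase when edges are deleted independently, and
$$\Delta(y')\le\Delta(y)\quad\text{for}\quad 0\le y'\le y.\tag{2.2.3}$$

Now let $M'\subset M$ be an arbitrary random submatching, with marginals $y'$. Then $H(M)\le H(M')+F(y-y')$. Also, $\phi(y'_e)+\phi(y_e-y'_e)-\phi(y_e)$ is $y_e$ times the binary entropy of $1-y'_e/y_e$. By (2.2.1),
$$D(M')\le D(M)+L\|y-y'\|+n\exp(-L).\tag{2.2.4}$$

The next bound is due to [OA26b]. We include a proof, based on the face-dimension idea of that paper.

**(2.3) Lemma.** *We have $\Delta(y)\le4n$ for all $y\in\mathcal M(V)$.*

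*Proof.* A matching of $V$ extends to a perfect matching of two copies of $V$: repeat it, and join each exposed vertex to its copy. By (2.2.3), it suffices to prove $\Delta\le2n$ on $\mathcal P(V)$.

Let $G(x)=-\sum_e(1-x_e)\ln(1-x_e)$, so $G\le n/2$ on $\mathcal P(V)$. Let $x$ minimize $3G-\Delta$ on $\mathcal P(V)$. If $x$ is a vertex, the minimum is $-n/2$, and the bound follows.

Suppose instead that $x$ is in the relative interior of a face $Q$ of positive dimension. Let $E'$ be the set of edges with $0<x_e<1$, and let $n'>0$ be the number of vertices they cover. On the direction space of $Q$, the Hessian of $h$ is $-C^{-1}$, where $C$ is the covariance matrix of the optimal random matching. So on that space the diagonal form with entries $1/x_e-3/(1-x_e)$, $e\in E'$, dominates $C^{-1}$. Multiplying by $C$ and taking the trace gives
$$\dim Q\le\sum_{e\in E'}x_e(1-x_e)\Bigl(\frac1{x_e}-\frac3{1-x_e}\Bigr)=|E'|-2n'.$$

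By the standard uncrossing of tight odd cuts [E+82], the affine hull of $Q$ is defined in $\mathbb R^{E'}$ by $n'$ degree equations and the equations of a laminar family of odd sets of size at least 3. Such a family has at most $n'/2$ members. Hence $\dim Q\ge|E'|-3n'/2$, a contradiction. ∎

## 3. The algorithm

Assume $\epsilon<1$ and let $J=\lceil16/\epsilon\rceil$. We fix an integer $L$, large in terms of $\epsilon$ alone, and put
$$k=L^{7(J+1)},\qquad \gamma_i=L^{7i}/k\quad\text{for}\quad i=0,\dots,J.$$
We take $L$ so large that
$$kL\le\exp(L/8).\tag{3.0.1}$$
We may assume that $n$ is large in terms of $\epsilon$, since otherwise we compute the hafnian exactly.

### (3.1) Maximizing with approximate tangents

We use a standard form of the ellipsoid method [G+88]. Let $Q$ be a 0-1 polytope with a polynomial time separation oracle. Let $f$ be a concave function on $Q$, with $|f|$ bounded by a polynomial in the input size. Suppose that for a rational $x\in Q$ we can compute in polynomial time an affine function $\ell_x$ such that
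$$\ell_x\ge f\ \text{ on } Q\qquad\text{and}\qquad \ell_x(x)\le f(x)+\eta.$$
Then in polynomial time we can find $x\in Q$ with $\ell_x(x)\ge\max f-1$.

Indeed, run the ellipsoid method in the affine hull of $Q$. At a center $x\in Q$, keep the half-space $\{\ell_x\ge\ell_x(x)\}$, stopping if $\ell_x$ is constant. The set $\{f\ge\max f-1\}$ contains a copy of $Q$ shrunk by a polynomial factor. So within polynomially many steps one of its points $x'$ is cut off, and then $\ell_x(x)\ge\ell_x(x')\ge\max f-1$. We return the center with the largest $\ell_x(x)$.

**(3.2) Lemma.** *Fix $\gamma>0$. Let $x\in\mathcal P(V)$ be rational, let $Y\subset V$, and let $p$ be the restriction of $x$ to $E(Y)$. There is a random matching $M_Y$ of $Y$ with marginals $y\le p$ and $\|p-y\|\le\gamma n$, and there is an affine function $\ell$, computable in polynomial time, such that*

*(a) $H(N\cap E(Y))\le\ell(x')$ for every random matching $N$ of $V$, where $x'$ is its vector of marginals;*

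*(b) $\ell(x)\le F(p)-D(M_Y)+O(n/L)$.*

*Proof.* We use only the edges with $p_e>0$. Let $\Omega=4/\gamma$ and $\lambda_e=p_e\exp(w_e)$. Consider the convex function
$$f(w)=\ln Z(\lambda)-\langle p,w\rangle\quad\text{on the cube}\quad 0\le w_e\le\Omega.$$
Its gradient is the vector of Gibbs marginals minus $p$. Let $M_Y$ be the Gibbs matching at a minimum point $w$, with marginals $y$.

If $w_e>0$, then $y_e\le p_e$ by optimality. If $w_e=0$, then $y_e\le\lambda_e=p_e$. Moreover, $y_e<p_e$ forces $w_e=\Omega$. Since $-K(y,p)\le\|p\|-\|y\|$, formula (2.1.2) gives
$$\min f\le\|p\|-D(M_Y)-\Omega\|p-y\|.\tag{3.2.1}$$
On the other hand, (2.1.1), (2.1.2) and Lemma 2.3 give $f\ge\|p\|-\Delta(p)\ge\|p\|-4n$. Hence $\|p-y\|\le\gamma n$.

Next we evaluate $f$. On the cube, $\lambda(\delta(v))\le\Lambda=\exp(\Omega)$ for all $v$. Let $\rho(S,v)$ be the probability that $v$ is exposed in the Gibbs matching of $S\subset Y$. Then
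$$\rho(S,v)=\Bigl(1+\sum_{u\in S\setminus v}\lambda_{uv}\,\rho(S\setminus v,u)\Bigr)^{-1}.$$
For arguments in $(0,1]$, the partial derivatives of $\ln\rho(S,v)$ in the variables $\ln\rho(S\setminus v,u)$ have absolute values summing to $1-\rho(S,v)\le\Lambda/(1+\Lambda)$. So for any fixed $\eta>0$, truncating the recursion at a constant depth gives $\ln\rho(S,v)$ within $\eta$ in polynomial time.

Now $1/Z(\lambda)$ is a product of $|Y|$ such probabilities, and each $q(e)$ is a product of two. So we obtain $f$ within $O(\eta n)$, and its gradient within $O(\eta n)$ in the norm $\|\cdot\|$. Take $\eta=1/(L(1+\Omega))$. Applying (3.1) to $-f$, we find $w$ with $f(w)\le\min f+O(n/L)$.

For this $w$, compute rationals $\theta_e$, $e\in E(Y)$, within $n^{-2}$ of $\ln(\lambda_e+n^{-2})$. Passing from $\lambda$ to $\exp(\theta)$ changes $\ln Z$ by $O(1)$. So we can compute $\zeta$ with $\ln Z(\exp\theta)\le\zeta\le\ln Z(\lambda)+O(n/L)$. Put $\ell(x')=\zeta-\sum_{e\in E(Y)}\theta_ex'_e$. Then (a) follows from (2.1.1), and (b) follows from (3.2.1). ∎

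### (3.3) Local families

A *local family* $\sigma$ assigns to each $X\subset V$ with $|X|\le k$ the law of a random matching $\sigma_X\subset E(X)$, so that $\sigma_X\cap E(X')$ has the law of $\sigma_{X'}$ whenever $X'\subset X$. Its marginals are well defined. We call $\sigma$ *admissible* for $x\in\mathcal P(V)$ if its marginals are at most $x$ and
$$\mathbf E\,\psi_B(\sigma_X)\le x(\delta(B))\quad\text{for all } B\subset V\text{ and all } X.\tag{3.3.1}$$
By (1.2.3), the restrictions of a random perfect matching with marginals $x$ form an admissible family.

The left side of (3.3.1) depends on $B$ only through $B\cap X$ and the parity of $|B|$. For each $X$, each intersection and each parity, we select a set $B$ minimizing $x(\delta(B))$. This is submodular minimization under a parity constraint, which takes polynomial time (Section 10.4 of [G+88]). We get polynomially many *selected* pairs $(X,B)$, and for the given $x$ their inequalities imply all of (3.3.1).

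### (3.4) The upper bound for the entropy

Given a rational $x\in\mathcal P(V)$, we remove *pieces* from $V$ in stages $i=0,\dots,J$. Let $Y$ denote the set of remaining vertices. In stage $i$, as long as possible, we remove a non-empty $P\subset Y$ with $|P|\le k$ such that the edges between $P$ and $Y\setminus P$ have $x$-weight at most $\gamma_i|P|$.

Let $\mathcal Q_i$ be the set of pieces removed in stages $0,\dots,i$, and let $Y_i$ be what remains. Let $W_i$ be the set of edges lying neither inside a piece of $\mathcal Q_i$ nor inside $Y_i$. Then
$$x(W_i)\le\gamma_in,\qquad\text{and}\qquad \gamma_i|X\cap Y_i|\le x(\delta(X))\ \text{ whenever }|X|\le k.\tag{3.4.1}$$
The second inequality holds because $X\cap Y_i$ could not be removed.

For $i<J$, apply Lemma 3.2 to $Y_i$ and $\gamma_i$, obtaining $M_{Y_i}$ and $\ell_i$. Put $\ell_J(x')=\sum_{e\in E(Y_J)}\phi(x'_e)$. For $x'\in\mathcal P(V)$ and a local family $\sigma$, let
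$$U_i(\sigma,x')=\sum_{P\in\mathcal Q_i}H(\sigma_P)+\sum_{e\in W_i}\phi(x'_e)+\ell_i(x'),\qquad U(x')=\max_\sigma\ \min_{0\le i\le J}U_i(\sigma,x').$$
The maximum is over local families with marginals exactly $x'$ that satisfy $\mathbf E\,\psi_B(\sigma_X)\le x'(\delta(B))$ for the selected pairs. Taking the restrictions of the random perfect matching that attains $h(x')$, and using subadditivity of entropy, we get
$$U(x')\ge h(x')\quad\text{for all}\quad x'\in\mathcal P(V).$$
At the point $x$ itself, the bound is nearly exact.

**(3.5) Theorem.** *We have $U(x)\le h(x)+4n/J+O(n/L)$.*

We prove Theorem 3.5 in Section 6.

### (3.6) Proof of Theorem 1.1

In the definition of $U$, replace every term $-s\ln s$ by a rational concave piecewise linear majorant with polynomially many pieces, so that the total error is at most 1. We get a linear program of polynomial size whose right-hand side is affine in $x'$. An optimal dual solution at $x'=x$ gives an affine function that bounds the value of the program for all $x'$ and equals it at $x$. This function majorizes $h$ on $\mathcal P(V)$. By Theorem 3.5, for $L$ large enough it exceeds $h(x)$ by at most $\epsilon n/2$ at $x$.

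If the support of $A$ has no perfect matching, return 0. Otherwise, let $Q$ be the perfect matching polytope of the support, which has a polynomial time separation oracle [G+88]. Round each $\ln a_e$ within $1/n$ and apply (3.1) to (1.2.1). We obtain a number between $\ln\operatorname{haf}A-2$ and $\ln\operatorname{haf}A+\epsilon n/2+1$. Adding 2, exponentiating and rounding up gives $\alpha$. ∎

## 4. Proof of Theorem 1.3

For a Gibbs matching and distinct vertices $u,v$, let
$$d(u,v)=\frac{q(uv)}{q(u)q(v)}.$$
We first show that $d$ behaves like a distance.

**(4.1) Lemma.** *Let $0<t\le1/400$, let $\kappa=t^6$, and suppose that $q(v)\ge t/2$ for all $v$.*

*(a) For distinct $u_0,\dots,u_j$ we have $d(u_0,u_j)\le\frac4t\sum_{i=1}^jd(u_{i-1},u_i)$.*

*(b) Every connected component of the graph of pairs with $d\le\kappa$ has at most $5/t$ vertices.*

*Proof.* We claim that for distinct $u,v,w$,
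$$q(uv)q(w)\le q(v)q(uw)+q(u)q(vw)+q(uvw).\tag{4.1.1}$$
Take a matching $M$ exposing $u$ and $v$, and a matching $N$ exposing $w$. Each of $u,v,w$ is an end of a path, possibly trivial, of their symmetric difference. A path has at most two ends, so for one of the three vertices its path contains neither of the other two. Exchange $M$ and $N$ along the path of the first such vertex.

If this vertex is $u$, the new matchings expose $v$ and $\{u,w\}$ respectively. If it is $v$, they expose $u$ and $\{v,w\}$. If it is $w$, the first one exposes $\{u,v,w\}$. In each case the map is injective and preserves the product of the weights. This proves (4.1.1).

Divide (4.1.1) by $q(u)q(v)q(w)$ and use $q(uvw)\le q(vw)$. We get $d(u,v)\le d(u,w)+(4/t)\,d(w,v)$, and (a) follows by induction.

Suppose the graph in (b) has a connected set of $m=\lceil4/t\rceil\le5/t$ vertices. By (a), all pairs in this set have $d\le20t^4<1/2$. Let $\xi$ be the number of exposed vertices in it. Then $\mathbf E\,\xi(\xi-1)<(\mathbf E\xi)^2/2$. But $\mathbf E\xi\ge2$, so $\mathbf E\,\xi(\xi-1)\ge(\mathbf E\xi)^2-\mathbf E\xi\ge(\mathbf E\xi)^2/2$. This is a contradiction. ∎

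**(4.2) Lemma.** *Let $x\in\mathcal P(V)$ and $t=\exp(-L)$. There are a laminar family $\mathcal F$ of at most $n$ sets and numbers $z_B\ge0$ such that every random matching $M$ with marginals $y\le x$ satisfies*
$$\Delta((1-t)x)\le D(M)+10L\|x-y\|+\frac12\sum_{B\in\mathcal F}z_B\Bigl(\mathbf E\,\psi_B(M)-x(\delta(B))\Bigr)+O(tLn).\tag{4.2.1}$$

*Proof.* We add a small amount of auxiliary edges, chosen by a fixed point argument.

Let $\mathcal B$ be the compact convex set of vectors $b\ge0$ with $b(\delta(v))\le t^2/4$ for all $v$. For $b\in\mathcal B$, put $p=(1-t)x+b$. By (2.1), we have $(1+1/t)b\in(3t/4)\mathcal M(V)$. So both $p$ and $p+b/t$ lie in $(1-t/4)\mathcal M(V)$. In particular, $h(p)$ is attained by a Gibbs matching. It has $q(v)\ge t/2$ for all $v$, and it depends continuously on $b$.

Let $\hat d(u,v)\le d(u,v)$ be the minimum, over paths from $u$ to $v$ in the complete graph, of the largest value of $d$ on an edge of the path. Define
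$$c_e=\bigl(\kappa/\hat d(e)-1\bigr)_+,\qquad T(b)_e=q(e)\,c_e.$$
If $c_e>0$, then Lemma 4.1 gives $q(e)\le d(e)\le20t^{-2}\hat d(e)$, so $T(b)_e\le20t^4$. Each vertex meets at most $5/t$ such edges, and $100t^3\le t^2/4$. Thus $T$ maps $\mathcal B$ continuously into itself. By Brouwer's theorem, we may choose $b$ with $T(b)=b$.

For this $b$, put $w_e=-\ln q(e)\ge0$. The Gibbs weights are
$$\lambda_e=p_e\exp(w_e)=\beta_e+c_e,\quad\text{where}\quad \beta_e=(1-t)x_e\exp(w_e).$$
By (2.1.2),
$$\ln Z(\lambda)=\|p\|-\Delta(p)+\langle p,w\rangle.\tag{4.2.2}$$
Apply (2.1.1) and (2.1.2) to the optimal random matching with marginals $p'=p+b/t\le(1+1/t)p$, and compare with (4.2.2). By Lemma 2.3,
$$\langle b,w\rangle\le t\bigl(\Delta(p')+K(p',p)\bigr)=O(tLn).\tag{4.2.3}$$

Let $\mathcal F$ consist of the components with at least two vertices of the graphs $\{d<\kappa\exp(-s)\}$, $s>0$. This family is laminar and has at most $n$ members. Let $z_B$ be the length of the set of $s$ for which $B$ is a component. Then
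$$\ln(1+c_e)=\sum_{B\in\mathcal F:\ e\subset B}z_B.\tag{4.2.4}$$
Since $q(e)\ge t^2\hat d(e)/4$ and $1+c_e\ge\kappa/\hat d(e)$, we also have
$$w_e\le9L+\ln(1+c_e).\tag{4.2.5}$$

Let $N$ be a matching, and let $\nu_B(N)$ be the number of vertices of $B$ that it exposes. Go through $\mathcal F$ from smaller sets to larger ones. In each set, pair up the exposed vertices not yet paired, leaving at most one. This puts $\lfloor\nu_B/2\rfloor$ pairs inside each $B$, and any subset of the pairs can be added to $N$. Expanding $\lambda=\beta+c$ and using (4.2.4), we obtain
$$Z(\lambda)\ge\sum_N\Bigl(\prod_{e\in N}\beta_e\Bigr)\exp\Bigl(\sum_Bz_B\lfloor\nu_B(N)/2\rfloor\Bigr).$$
Now apply (2.1.1) and (2.1.2) to $M$. Since $K(y,(1-t)x)\le tn$,
$$\ln Z(\lambda)\ge\|y\|-D(M)+\langle y,w\rangle-tn+\sum_Bz_B\,\mathbf E\lfloor\nu_B(M)/2\rfloor.$$
We combine this with (4.2.2), (4.2.3) and (2.2.3), using $\|p\|\le\|x\|$ and $p\le x+b$:
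$$\Delta((1-t)x)\le D(M)+\|x-y\|+\langle x-y,w\rangle-\sum_Bz_B\,\mathbf E\lfloor\nu_B(M)/2\rfloor+O(tLn).$$
By (4.2.4) and (4.2.5),
$$\langle x-y,w\rangle\le9L\|x-y\|+\sum_Bz_B\bigl(x(E(B))-y(E(B))\bigr).$$
Finally,
$$x(E(B))=\frac{|B|-x(\delta(B))}2,\qquad |M\cap E(B)|+\Bigl\lfloor\frac{\nu_B(M)}2\Bigr\rfloor=\frac{|B|-\psi_B(M)}2,$$
and (4.2.1) follows. ∎

### (4.3) Proof of Theorem 1.3

Let $\mathcal L=\{B\in\mathcal F:\ x(\delta(B))\le L^2\}$. Let $o(B)\in\{0,1\}$ be the parity of $|B|$, so that $o(B)\le x(\delta(B))$. Applying (4.2.1) to the empty matching gives
$$\sum_{B\in\mathcal F}z_B\bigl(x(\delta(B))-o(B)\bigr)=O(Ln),\qquad\text{and hence}\qquad\sum_{B\in\mathcal F\setminus\mathcal L}z_B=O(n/L).\tag{4.3.1}$$

Let $M$ satisfy (1.3.1). We go through the sets $B\in\mathcal L$ one by one. If currently $\mathbf E\,\psi_B>x(\delta(B))$, we toss an independent coin, and on heads we delete edges of $\delta(B)$ until at most $o(B)$ remain. On heads, $\psi_B$ becomes $o(B)$, so we can choose the bias of the coin to make $\mathbf E\,\psi_B=x(\delta(B))$. The number of deleted edges is at most the decrease of $\psi_B$, and no other $\psi_{B'}$ increases.

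We end with $M'\subset M$ satisfying (1.2.3) for all $B\in\mathcal L$, having deleted at most $n/L^2$ edges on average. By (2.2.4), $D(M')\le D(M)+O(n/L)$.

Apply (4.2.1) to $M'$. The terms with $B\in\mathcal L$ are non-positive. For the other sets, $\mathbf E\,\psi_B(M')-x(\delta(B))\le1$ by (1.2.2), so by (4.3.1) they contribute $O(n/L)$. ∎

## 5. Cutting along a laminar family

We now cut long chains of a laminar family into short segments, in a way that preserves parity. This lets us apply Theorem 1.3 repeatedly.

**(5.1) Lemma.** *Let $\mathcal L$ be a laminar family on $V$ and let $R\ge1$. There are $r\le5n/R$ pairs $B_j^-\subset B_j^+$ of its members such that the sets $X_j=B_j^+\setminus B_j^-$ are disjoint, $|X_j|<R$, and every $B\in\mathcal L$ is of one of three types:*

*(a) $|B|<R$ and $B\subset X_0$, where $X_0=V\setminus(X_1\cup\dots\cup X_r)$;*

*(b) $B\subset X_j$ for some $j\ge1$;*

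*(c) $B_j^-\subset B\subset B_j^+$ for some $j\ge1$.*

*If $W$ is the union of all $\delta(B_j^-)$ and $\delta(B_j^+)$, then in cases (b) and (c) we have $\delta(B)\subset E(X_j)\cup W$.*

*Proof.* Call a member *big* if it has at least $R$ elements. Under inclusion, the big members form a forest with at most $n/R$ leaves. Join each node that has exactly one child to that child. This partitions the forest into at most $2n/R$ chains, since the bottom of a chain is a leaf or a branching node.

The differences between the top and the bottom of the chains are disjoint, because the smallest big set containing a vertex of such a difference belongs to that chain. Split each chain into runs on which $\lfloor|B|/R\rfloor$ is constant. A chain whose difference has $s$ elements gives at most $2+s/R$ runs, so there are at most $5n/R$ runs. Let $B_j^-$ and $B_j^+$ be the ends of the $j$-th run; they may coincide.

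Big members are of type (c). Any other member is contained in or disjoint from each big one, so it is of type (a) or (b). In cases (b) and (c), an edge of $\delta(B)$ that is not inside $X_j$ crosses $B_j^-$ or $B_j^+$. ∎

### (5.2) Collapsing a set

Let $x\in\mathcal P(V)$ and let $S\subset V$, possibly empty, satisfy $x(\delta(S))\le2L^2$. To *collapse* $S$, we replace it by a *clique* $\Gamma$ of $m$ new vertices, where $8L^2\le m\le8L^2+2$ and $m\equiv|S|\pmod2$. We keep $x$ on $E(V\setminus S)$, and for $v\notin S$ and distinct $g,g'\in\Gamma$ we put
$$x'_{vg}=\frac1m\sum_{u\in S}x_{vu},\qquad x'_{gg'}=\frac{1-x(\delta(S))/m}{m-1}.$$
All degrees remain equal to 1. Let $B'$ be a set of vertices after the collapse.

**(5.2.1)** If $B'$ contains $\Gamma$ or is disjoint from it, then it corresponds to a subset of $V$ with the same parity and the same cut weight.

**(5.2.2)** If $B'$ splits $\Gamma$, then the edges of $\delta(B')$ that meet $\Gamma$ have weight at least 1.

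To check (5.2.2), pass to the complement if necessary, so that $j=|B'\cap\Gamma|\le m/2$. If $j=1$, let $s$ be the weight from one vertex of $\Gamma$ to $B'\setminus\Gamma$. The weight in question is then $(1-s)+(m-1)s\ge1$. If $j\ge2$, the edges inside $\Gamma$ already contribute at least $\frac34\cdot\frac{2(m-2)}{m-1}\ge1$.

By Edmonds' theorem, $x'$ lies in the perfect matching polytope. Several disjoint sets can be collapsed one after another. The order does not matter, so (5.2.2) holds for each of the cliques.

If $V'\supset V$ and $E'\subset E(V)$, the *restriction* of a local family $\sigma$ to $E'$ is the local family on $V'$ given by $X\mapsto\sigma_{X\cap V}\cap E'$.

**(5.3) Lemma.** *Let $\sigma$ be admissible for $x\in\mathcal P(V)$ and let $t=\exp(-L)$. There are $V'\supset V$, $x'\in\mathcal P(V')$ and $E'\subset E(V)$, with $x'=x$ on $E'$, such that*

*(a) $|V'\setminus V|+x(E\setminus E')=O(n/L^3)$;*

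*(b) the restriction of $\sigma$ to $E'$ is admissible for $x'$;*

*(c) $\Delta((1-t)x)\le\Delta\bigl((1-L^{-8})x'\bigr)+O(n/L)$.*

*Proof.* Take $\mathcal L$ from Theorem 1.3 and apply Lemma 5.1 with $R=L^5$. Then $x(W)\le10n/L^3$ and $x(\delta(X_j))\le2L^2$ for $j\ge1$.

Let $x^0$ be obtained from $x$ by collapsing each of $X_1,\dots,X_r$. For $j\ge1$, let $x^j$ be obtained from $x$ by collapsing $B_j^-$ and $V\setminus B_j^+$. The original vertices of $x^j$ are exactly those of $X_j$. Let $x'$ be the disjoint union of the *blocks* $x^0,\dots,x^r$, and let $E'=E(X_0)\cup\dots\cup E(X_r)$. We have added $3r$ cliques and $E\setminus E'\subset W$, so (a) holds.

For (b), note that $x'(\delta(B'))$ is additive over the intersections of $B'$ with the blocks, while $\psi_{B'}$ is subadditive on matchings contained in $E'$. So we may assume that $B'$ lies in one block. If $B'$ splits no clique, (3.3.1) follows from (5.2.1), the admissibility of $\sigma$ and the monotonicity of $\psi$. If $B'$ splits a clique, then by (5.2.2) the restricted family never uses a part of $\delta(B')$ of weight at least 1. Then (3.3.1) follows from (1.2.2).

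For (c), let $M'$ have marginals $(1-L^{-8})x'$ and least deficiency. Let $M=(M'\cap E')\setminus W$. This is a random matching of $V$ dominated by $x$, and $D(M)\le D(M')$ by (2.2.2). Its marginals $y$ satisfy $\|x-y\|\le n/L^8+x(W)\le n/L^2$.

To each $B\in\mathcal L$ we assign a set $B'\subset V'$. For types (a) and (b), let $B'=B$. For type (c), let $B'$ be the union of $B\cap X_j$ and the clique that replaces $B_j^-$ in $x^j$. In all cases $B'$ has the same parity and cut weight as $B$, we have $|B'|\le2R$, and $M\cap\delta(B)\subset M'\cap\delta(B')$. Every vertex is exposed by $M'$ with probability $L^{-8}$. So by (1.2.2),
$$\mathbf E\,\psi_B(M)\le\mathbf E\,\psi_{B'}(M')\le x(\delta(B))+2L^{-3}.$$
Since $|\mathcal L|\le n$, conditions (1.3.1) hold, and Theorem 1.3 gives (c). ∎

**(5.4) Lemma.** *Let $\sigma$ be admissible for $x\in\mathcal P(V)$ and let $t=\exp(-L)$. There are $V^*\supset V$, $x^*\in\mathcal P(V^*)$ and $E^*\subset E(V)$, with $x^*=x$ on $E^*$, such that the restriction of $\sigma$ to $E^*$ is admissible for $x^*$ and*
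$$|V^*\setminus V|+x(E\setminus E^*)=O(t^{1/8}n),\qquad \Delta(x)\le\Delta((1-t)x^*)+O(t^{1/8}n).$$

*Proof.* Let $L_0=L$ and $L_{s+1}=\exp(L_s/8)$, and put $t_s=\exp(-L_s)$. Then $L_{s+1}^{-8}=t_s$ and $\sum_{s\ge1}1/L_s=O(t^{1/8})$. By continuity of $\Delta$, there is an $s$ such that $\Delta(x)\le\Delta((1-t_s)x)+t^{1/8}n$.

Apply Lemma 5.3 with the parameters $L_s,L_{s-1},\dots,L_1$ in turn, each time to the output of the previous step. Let $E^*$ consist of the edges of $E(V)$ kept in every step. The number of vertices stays below $2n$, and adding the errors completes the proof. ∎

The algorithm does not construct $x^*$. We use it only in the analysis.

## 6. Proof of Theorem 3.5

We return to the parameters of Section 3. Let $\sigma$ attain $U(x)$. It has marginals $x$ and is admissible for $x$.

### (6.1) Choosing a stage

We have $U_J(\sigma,x)=F(x)-\sum_{P\in\mathcal Q_J}D(\sigma_P)$. If the sum is at least $4n$, then $U(x)\le h(x)$ by Lemma 2.3. Otherwise there is an $i<J$ such that
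$$\sum_{P\in\mathcal Q_{i+1}\setminus\mathcal Q_i}D(\sigma_P)\le\frac{4n}J.\tag{6.1.1}$$
Let $\gamma=\gamma_i$. Then $1/k\le\gamma\le L^{-14}$ and $\gamma_{i+1}=\gamma L^7$.

Apply Lemma 5.4, and let $\sigma^*$ be the restriction of $\sigma$ to $E^*$. By (3.0.1),
$$|V^*\setminus V|+2x(E\setminus E^*)\le\gamma n.\tag{6.1.2}$$

Take the union of independent copies of $M_{Y_i}$ and of $\sigma_P$ for $P\in\mathcal Q_i$. Let $M^0$ be its intersection with $E^*$. By Lemma 3.2(b) and (2.2.2),
$$U(x)\le U_i(\sigma,x)\le F(x)-D(M^0)+O(n/L).$$
In view of Lemma 5.4, it remains to prove that
$$\Delta((1-t)x^*)\le D(M^0)+4n/J+O(n/L).\tag{6.1.3}$$
The matching $M^0$ is dominated by $x^*$. By Lemma 3.2, (3.4.1) and (6.1.2), it exposes at most $5\gamma n$ vertices of $V^*$ on average.

### (6.2) Repairing the parities

Take the family $\mathcal L$ of Theorem 1.3 for $x^*$. Apply Lemma 5.1 on $V^*$ with $R=1/(\gamma L^3)\le k$. Since $|V^*|\le2n$,
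$$x^*(W)\le20\gamma L^5n\qquad\text{and}\qquad\sum_{j\ge1}x^*(\delta(X_j))\le20\gamma L^5n.\tag{6.2.1}$$

An *atom* is a non-empty intersection of a set $X_j$, $j\ge1$, with a piece of $\mathcal Q_{i+1}$ or with $Y_{i+1}$. For each $j\ge1$, independently of each other and of $M^0$, we build a random matching $M_j$ in two steps.

1. Draw $N_j$ with the law of $\sigma^*_{X_j}$. For an atom $C\subset X_j$, let $S_C$ be the set of vertices covered by $N_j\cap E(C)$.
2. Independently for each atom $C\subset X_j$, replace $N_j\cap E(C)$ by a fresh sample of $\sigma^*_C$, conditioned to cover exactly $S_C$.

The result $M_j$ is a matching that covers the same vertices as $N_j$ and has the same marginals. By (1.2.2) and admissibility,
$$\mathbf E\,\psi_B(M_j)=\mathbf E\,\psi_B(N_j)\le x^*(\delta(B))\quad\text{for all } B\subset V^*.\tag{6.2.2}$$
Let
$$M=\Bigl(\bigl(M^0\cap E(X_0)\bigr)\cup M_1\cup\dots\cup M_r\Bigr)\setminus W.$$

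We check (1.3.1) for $M$. Its marginals $y$ are at most $x^*$, and outside $W$ they are at least those of $M^0$. Hence $\|x^*-y\|\le5\gamma n+x^*(W)\le n/L^2$.

If $B\in\mathcal L$ has type (b) or (c), then $M\cap\delta(B)\subset M_j$, and by (6.2.2) the set $B$ contributes nothing to the sum in (1.3.1). If $B$ has type (a), then $M\cap\delta(B)\subset M^0$. By (1.2.2), it contributes at most the expected number of vertices of $B$ exposed by $M^0$. A vertex lies in fewer than $R$ sets of type (a), so the total contribution is at most $5\gamma nR\le n/L^2$.

Therefore, by Theorem 1.3 and (2.2.2),
$$\Delta((1-t)x^*)\le D\bigl(M^0\cap E(X_0)\bigr)+\sum_{j\ge1}D(M_j)+O(n/L).\tag{6.2.3}$$

### (6.3) The cost of the repair

By construction,
$$H(M_j)\ge H(M_j\mid N_j)=\sum_{C\subset X_j}\bigl(H(\sigma^*_C)-H(S_C)\bigr).$$
An edge between different atoms of $X_j$ belongs to $W_{i+1}$. Hence
$$\sum_{j\ge1}D(M_j)\le\sum_CD(\sigma^*_C)+\sum_CH(S_C)+\sum_{j\ge1}\ \sum_{e\in W_{i+1}\cap E(X_j)}\phi(x_e).\tag{6.3.1}$$

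We use the following consequence of (2.2.1) and (3.0.1).

**(6.3.2)** If at most $nk$ numbers in $[0,1]$ have sum $O(n/L^2)$, then their values of $\phi$ have sum $O(n/L)$.

By (3.4.1) and (6.3.2), the last sum in (6.3.1) is $O(n/L)$.

Next, $H(S_C)\le\sum_{v\in C}\phi\bigl(\mathbf P(v\notin S_C)\bigr)$. Over all atoms, these probabilities add up to at most
$$2\bigl(x(E\setminus E^*)+x(W_{i+1})+x^*(W)\bigr)=O(n/L^2).$$
So the middle sum in (6.3.1) is also $O(n/L)$.

In the first sum there are three kinds of atoms.

*Atoms inside $Y_{i+1}$.* By (3.4.1), (6.1.2) and (6.2.1), their total size is at most
$$\frac1{\gamma L^7}\sum_{j\ge1}x\bigl(\delta(X_j\cap V)\bigr)\le\frac{20\gamma L^5n+\gamma n}{\gamma L^7}\le\frac{21n}{L^2}.$$
Since $D(\sigma^*_C)\le\sum_{e\in E(C)}\phi(x_e)$, they contribute $O(n/L)$ by (6.3.2).

*Atoms inside pieces of $\mathcal Q_{i+1}\setminus\mathcal Q_i$.* By (2.2.2), the atoms inside a piece $P$ contribute at most $D(\sigma_P)$. By (6.1.1), the total is at most $4n/J$.

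*Atoms inside pieces of $\mathcal Q_i$.* Here $\sigma^*_C$ has the law of $M^0\cap E(C)$. By (2.2.2), these atoms contribute at most $D(M^0)-D(M^0\cap E(X_0))$.

Substituting these bounds into (6.3.1) and (6.2.3) gives (6.1.3). This completes the proofs of Theorems 3.5 and 1.1. ∎

## 7. Ramifications

### (7.1) Matchings of a given size

Consider a graph on $n$ vertices with non-negative weights, and let $Z_m$ be the total weight of its matchings with $m$ edges. Add $n-2m$ new vertices, joined with weight 1 to all old vertices and not to each other. The hafnian of the new graph is $(n-2m)!\,Z_m$, and the graph has at most $2n$ vertices. Thus Theorem 1.1 approximates every coefficient of the matching polynomial of any graph within a factor of $(1+\epsilon)^n$ in deterministic polynomial time.

### (7.2) Subgraphs with given degrees

Consider a graph with $m$ edges and degrees $d_v$, and let $0\le f_v\le d_v$ be integers. Following Tutte [Tu54], replace each vertex $v$ by a complete bipartite graph between its $d_v$ edge-ends and $d_v-f_v$ new vertices. Every spanning subgraph with degrees $f_v$ corresponds to exactly $\prod_v(d_v-f_v)!$ perfect matchings of the resulting graph, which has at most $4m$ vertices. Hence the number of such subgraphs, or their total weight under non-negative edge weights, can be approximated within a factor of $(1+\epsilon)^m$ in deterministic polynomial time.
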